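# The exact growth rate of weak coloring numbers in minor-closed classes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to a constant factor, the maximum $r$-th weak coloring number in every proper minor-closed class of graphs. It was previously known only up to a factor $O(r)$, except for classes of bounded treewidth. In particular, the growth rate is $\Theta(r^3)$ for planar graphs, $\Theta(r^{t-2})$ for $K_t$-minor-free graphs, and $\Theta(r^s)$ for $K_{s,m}$-minor-free graphs with $3\le s\le m$.

## 1. Introduction

Given an ordering of the vertices of a graph $G$, a vertex $v$ *weakly $r$-reaches* $z$ if some $v$–$z$ path of length at most $r$ has $z$ as its least vertex. The weak coloring number $\mathrm{wcol}_r(G)$ is the minimum, over all orderings, of the largest number of vertices weakly $r$-reached from one vertex. For a class $\mathcal C$, let $\mathrm{wcol}_r(\mathcal C)=\max_{G\in\mathcal C}\mathrm{wcol}_r(G)$. Logarithms are in base 2.

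### Previous results

Hodor, La, Micek and Rambaud [6] proved that if $X$ has rooted 2-treedepth $\mathrm{rtd}_2(X)=t\ge2$, then the growth rate for $X$-minor-free graphs is $\Omega(r^{t-2})$ and $O(r^{t-1}\log r)$. The lower bound comes from a construction of Grohe et al. [4].

The best general result is in their 2026 paper [7]. Let $\mathcal C$ be a proper minor-closed class, and let $t\ge3$ be the least rooted 2-treedepth of a graph outside $\mathcal C$. Depending on a second parameter, *simple* rooted 2-treedepth, they show that $\mathrm{wcol}_r(\mathcal C)$ is either

- $\Omega(r^{t-2})$ and $O(r^{t-1})$, or
- $\Omega(r^{t-2}\log r)$ and $O(r^{t-1}\log r)$.

They show that the lower bounds are tight when $\mathcal C$ excludes a planar graph. They also settle classes excluding a forest, where the rate is $\Theta(1)$ if a path is excluded and $\Theta(\log r)$ otherwise.

### New results

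We close the remaining gap for every class. The answer involves a new family of obstructions, of unbounded treewidth.

A *marked graph* is a nonnull graph with a set of marked vertices, at least one in each component. An ordinary graph is regarded as having all its vertices marked. To *attach* a marked graph $Y$ at a marked vertex $u$, add a disjoint copy of $Y$, keep its marks, and join $u$ to all its marked vertices. The *cone* $Y^+$ is obtained by attaching $Y$ to $K_1$. The vertex of $K_1$ is its *apex*.

For a family $\mathcal X$ of marked graphs, let $\mathbf T(\mathcal X)$ consist of the marked graphs obtained from an edgeless graph by finitely many successive attachments of members of $\mathcal X$. Define three sequences of families.

- $\mathcal R_1$ consists of the edgeless graphs, and $\mathcal R_{t+1}=\mathbf T(\mathcal R_t)$.
- $\mathcal S_2$ consists of the disjoint unions of paths, and $\mathcal S_{t+1}=\mathbf T(\mathcal S_t)$.
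- $\mathcal Q_3$ consists of the marked graphs having a plane drawing with all marked vertices on the outer face, and $\mathcal Q_{t+1}=\mathbf T(\mathcal Q_t)$.

Up to taking subgraphs, $\mathcal R_t$ and $\mathcal S_t$ are the families of [7]. In particular, $\mathrm{rtd}_2(X)\le t$ if and only if $X$ is a subgraph of a member of $\mathcal R_t$. The families $\mathcal Q_t$ are new. Members of $\mathcal S_3$ are outerplanar, so $\mathcal S_t\subseteq\mathcal Q_t$ for $t\ge3$. Also $K_t\in\mathcal R_t\cap\mathcal S_t$.

We say that $\mathcal C$ *contains* a family if it contains the underlying graphs of all its members.

**Theorem 1.** Let $\mathcal C$ be a proper minor-closed class containing all forests. Let $t\ge3$ be the least integer such that $\mathcal C$ does not contain $\mathcal R_t$. Then
$$
\mathrm{wcol}_r(\mathcal C)=
\begin{cases}
\Theta(r^{t-2})&\text{if $\mathcal C$ does not contain $\mathcal S_t$,}\\
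\Theta(r^{t-2}\log r)&\text{if $\mathcal C$ contains $\mathcal S_t$ but not $\mathcal Q_t$,}\\
\Theta(r^{t-1})&\text{if $\mathcal C$ contains $\mathcal Q_t$.}
\end{cases}
$$

**Corollary 2.** The growth rates in the last column hold.

| Class | Previous lower bound | Previous upper bound | This paper |
|---|---|---|---|
| planar, or bounded Euler genus | $r^2\log r$ [10] | $r^3$ [8] | $\Theta(r^3)$ |
| $K_t$-minor-free, $t\ge5$ | $r^{t-2}$ [4] | $r^{t-1}$ [8] | $\Theta(r^{t-2})$ |
| $K_{s,m}$-minor-free, $3\le s\le m$ | $r^{s-1}\log r$ [10] | $r^s\log r$ [6] | $\Theta(r^s)$ |

Moreover, for every graph $X$ with an edge, $X$-minor-free graphs satisfy $\mathrm{wcol}_r=O(r^{\mathrm{rtd}_2(X)-1})$. For each value of $\mathrm{rtd}_2(X)$ that is at least 4, some $X$ attains this bound.

The last statement removes the logarithm from the main theorem of [6] and shows that the resulting bound is optimal. The planar case answers Question 1 of [6]. The upper bound for $K_{s,m}$ was conjectured by van den Heuvel and Wood [9].

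**Methods.** We use the rich models of [6, 7], and Section 6 adapts the induction of those papers. There are three new ingredients:

- a planar graph with quadratic weak reachability on its outer face (Lemma 4);
- a linear bound when a rich star is excluded (Lemma 11);
- a theorem that reduces excluding a member of $\mathcal Q_3$ to a setting that behaves like bounded treewidth (Theorem 12).

Apart from textbook facts, the proof of Theorem 1 uses two external results, stated in Section 3.

## 2. Lower bounds

For a marked graph $Y$, let $\mu_r(Y)$ be the minimum, over all orderings of $V(Y)$, of the largest number of vertices weakly $r$-reached from a *marked* vertex. Thus $\mu_r(Y)\le\mathrm{wcol}_r(Y)$.

Let $H_h$ be the complete binary tree with levels $0,\dots,h$, together with a left-to-right path through each level. Mark the $2^h$ leaves of the tree. In the natural drawing the leaves lie on the outer face, so $H_h\in\mathcal Q_3$. The maximum degree is at most 5, and every bounded face is a triangle or a quadrilateral.

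**Lemma 3.** Let $Z\subseteq V(H_h)$.

(a) Every component of $H_h-Z$ has diameter at most $2h+20|Z|$.

(b) If $|Z|\le\lfloor h/2\rfloor$, then some component of $H_h-Z$ contains at least $3/4$ of the leaves.

*Proof.* (a) Let $u\ne v$ lie in one component. Let $P$ be the $u$–$v$ path in the tree, and let $Q$ be a $u$–$v$ path avoiding $Z$. Add edge sets modulo 2. Then $P+Q$ is a sum of boundaries of distinct bounded faces. Write this sum as $A+B$, where $A$ comes from faces incident with $Z$ and $B$ from the others.

The edge set $P+A=Q+B$ has at most $2h+20|Z|$ edges, and none is incident with $Z$. Its only odd-degree vertices are $u$ and $v$, so it contains a $u$–$v$ path.

(b) Put $k=\lfloor h/2\rfloor$. Some level $\ell\ge h-k\ge k$ avoids $Z$. A leaf lies in the component containing this level unless its tree path up to the level meets $Z$. Each vertex of $Z$ lies on these paths for at most a $2^{-\ell-1}$ fraction of the leaves. The fraction lost is at most $k2^{-k-1}\le1/4$. ∎

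**Lemma 4.** $\mu_{12h}(H_h)\ge\frac14\lfloor h^2/4\rfloor$.

*Proof.* Fix an ordering and choose a leaf $v$ uniformly at random. Let $D_i(v)$ be the vertex set of the subtree rooted $i$ levels above $v$. It induces a copy of $H_i$.

Fix $1\le i\le h$, condition on $D_i(v)=D$, and put $k=\lfloor i/2\rfloor$. Let $C_0=D$. For $j=1,\dots,k$, let $z_j$ be the least vertex of $C_{j-1}$. Let $C_j$ be the component of $H_h[D]-\{z_1,\dots,z_j\}$ containing at least $3/4$ of the leaves in $D$. It exists by Lemma 3(b), and $C_j\subseteq C_{j-1}$. These choices depend only on $D$ and the ordering.

If $v\in C_k$, then Lemma 3(a) gives a $v$–$z_j$ path inside $C_{j-1}$ of length at most $2i+20k\le12h$. Hence $v$ weakly $12h$-reaches every $z_j$.

We have $v\in C_k$ with probability at least $3/4$. For each $j$, we have $z_j\in D_{i-1}(v)$ with probability at most $1/2$. So the expected number of vertices of $D_i(v)\setminus D_{i-1}(v)$ reached by $v$ is at least $k/4$.

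These sets are disjoint for different $i$. The expected total is therefore at least $\frac14\sum_{i=1}^h\lfloor i/2\rfloor=\frac14\lfloor h^2/4\rfloor$. ∎

The next lemma is the amplification argument of [4], applied to marked graphs.

**Lemma 5.** For every marked graph $Y$ and every $r\ge1$, some $Y'\in\mathbf T(\{Y\})$ satisfies $\mu_{2r}(Y')\ge r\,\mu_r(Y)$.

*Proof.* Put $m=\mu_r(Y)$ and $G_0=K_1$. Obtain $G_{i+1}$ by attaching $rm$ copies of $Y$ at every marked vertex of $G_i$. We show by induction that $\mu_{r+i}(G_i)\ge im$ for $0\le i\le r$.

Let $i<r$ and order $V(G_{i+1})$. Some marked vertex $u$ of $G_i$ weakly $(r+i)$-reaches at least $im$ vertices within $G_i$. If each new copy attached at $u$ has a marked vertex preceding $u$, then $u$ weakly 1-reaches at least $rm\ge(i+1)m$ vertices.

Otherwise, in some new copy attached at $u$, all marked vertices follow $u$. One of them, $v$, weakly $r$-reaches at least $m$ vertices of that copy. Using the edge $vu$, it also weakly $(r+i+1)$-reaches the $im$ vertices of $G_i$ reached by $u$. ∎

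**Proposition 6.** The maximum of $\mu_r$ is $\Omega(r^{t-1})$ on $\mathcal R_t$, is $\Omega(r^{t-2}\log r)$ on $\mathcal S_t$, and is $\Omega(r^{t-1})$ on $\mathcal Q_t$.

*Proof.* By Lemma 5 and monotonicity in $r$, it suffices to treat $\mathcal R_1$, $\mathcal S_2$ and $\mathcal Q_3$. The first case is trivial, and the third is Lemma 4.

For the second, take an ordered $r$-vertex path. Repeatedly delete the least vertex and keep a largest remaining component. At least $\log(r+1)$ vertices are deleted, and the last one weakly $r$-reaches them all. ∎

The cone over a member of $\mathcal Q_3$ is planar, so all members of $\mathcal Q_4$ are planar. We have thus already obtained planar graphs with $\mathrm{wcol}_{24h}\ge3h\lfloor h^2/4\rfloor$.

## 3. Framework for the upper bounds

From now on $r\ge2$. A vertex set is *connected* if it is nonempty and induces a connected subgraph. We identify components with their vertex sets. Two disjoint sets are *adjacent* if an edge joins them. A *transversal* of a family is a set meeting all its members.

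### Instances and models

An *instance* $(G,\mathcal F)$ is a connected graph $G$ with a family $\mathcal F$ of connected sets that is closed under taking connected supersets. Members of $\mathcal F$ are called *heavy*. For a connected set $C$, let $\mathcal F|C$ be the family of heavy subsets of $C$. A *subinstance* is an instance $(G[C],\mathcal F')$ with $\mathcal F'\subseteq\mathcal F$.

We use two classes of instances, both closed under subinstances.

- $\mathfrak M_k$ consists of the instances in which $G$ is $K_k$-minor-free.
- $\mathfrak T_w$, for $w\ge1$, consists of the instances in which every pairwise intersecting subfamily of $\mathcal F$ has a transversal of size at most $w$. We call these instances *thin*.

A *model* of $Y$ in $G$ assigns disjoint connected *branch sets* to the vertices of $Y$, so that adjacent vertices receive adjacent sets. It is *$\mathcal F$-rich*, or just *rich*, if the branch set of every marked vertex is in $\mathcal F$. For a class $\mathfrak I$ of instances, $\mathfrak I[Y_1,\dots,Y_p]$ consists of those with no rich model of any $Y_i$.

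### Sequences

Let $S=(s_1,\dots,s_m)$ be a sequence of distinct vertices of a connected graph $G$. A vertex $v$ *reaches* $s_i$ if $G-\{s_1,\dots,s_{i-1}\}$ contains a $v$–$s_i$ path of length at most $r$.

- The *width* of $S$ is the largest number of its terms reached by one vertex of $G$.
- $S$ is *$a$-tame* if $G-C$ has at most $a$ components for every component $C$ of $G-S$.
- $S$ *solves* $(G,\mathcal F)$ if it meets every heavy set. Equivalently, no component of $G-S$ is heavy.

If all connected sets are heavy, a solving sequence lists every vertex, and its width is an upper bound on $\mathrm{wcol}_r(G)$.

A sequence of $m$ vertices is $m$-tame and has width at most $m$. A sequence whose vertices form a connected set is 1-tame. Any vertex is within distance $r$ of at most $2r+1$ vertices of a given shortest path.

For a function $g\ge1$, a *$g$-sequence* is an $O(1)$-tame sequence of width $O(g(r))$. The implied constants may depend on fixed parameters such as $k$, $w$ and the excluded marked graphs. They never depend on $r$ or on the instance. A class is *$g$-solvable* if, for every $r$, each of its instances is solved by a $g$-sequence.

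To *continue* $S$ for one round, append a possibly empty sequence $S_C$ in $G[C]$ for each component $C$ of $G-S$. Suppose $S$ is $a$-tame of width at most $p$, and every $S_C$ is $a'$-tame of width at most $p'$ in $G[C]$. Then the result has width at most $p+p'$. It is $(a+a')$-tame, because the complement of a set $C'\subseteq C$ is the union of $V(G)\setminus C$ and $C\setminus C'$. Thus **boundedly many rounds of $g$-sequences form a $g$-sequence.**

### Two external results

The first is derived in [6, Section 3] from [2, Lemma 21], which uses the graph minor structure theorem.

**Theorem A.** For all $k,d$ there is $\delta$ with the following property. Let $G$ be connected and $K_k$-minor-free, and let $\mathcal A$ be a family of connected sets with no $d$ pairwise disjoint members. Then $\mathcal A$ has a connected transversal that can be ordered with width at most $\delta r$.

The second is a consequence of the rooted grid theorem in [5, Section 3], which builds on Marx, Seymour and Wollan [11].

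**Theorem B.** For every $Y\in\mathcal Q_3$ there is an integer $b\ge1$ such that, for every graph $H$ and every $U\subseteq V(H)$, one of the following holds.

1. $H$ has a model of $Y$ in which the branch set of every marked vertex meets $U$.
2. There is a set $Z$ of at most $b$ vertices such that every component of $H-Z$ contains at most $|U|/2$ vertices of $U$.

Precisely, [5] shows that if (1) fails, then some induced subgraph $H'$ containing $U$ has a tree decomposition of width bounded in terms of $Y$, with the neighborhood of each component of $H-V(H')$ contained in a bag. A centroid bag with respect to $U$ gives (2).

## 4. Asteroidal triples

Three disjoint connected subsets $A_1,A_2,A_3$ of a set $M$ form an *asteroidal triple in $M$* if, for each $i$, the other two lie in one component of $G[M\setminus A_i]$.

Put $\mathcal F^{(0)}=\mathcal F$. Let $\mathcal F^{(j+1)}$ consist of the connected sets $M$ such that three members of $\mathcal F^{(j)}$ form an asteroidal triple in $M$. These families decrease with $j$, and each $(G,\mathcal F^{(j)})$ is a subinstance of $(G,\mathcal F)$. The construction commutes with restriction to a connected set.

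Let $\kappa_H(X,Y)$ be the maximum number of disjoint paths in $H$ from $X\cap V(H)$ to $Y\cap V(H)$. One-vertex paths are allowed. Put $J(n)=n4^n$.

**Lemma 7 (rerouting).** Let $H$ be an induced subgraph of $G$, and let $W\subseteq V(H)$ have size at most $n$. Every $M\in\mathcal F^{(J(n))}$ with $M\subseteq V(H)$ contains a heavy set $A$ such that
$$\kappa_{H-A}(X,Y)=\kappa_H(X,Y)\qquad\text{for all }X,Y\subseteq W.$$
In particular, $A\cap W=\emptyset$.

*Proof.* Define the *deficiency* of a set $M$ as
$$\sum_{X,Y\subseteq W}\bigl(\kappa_H(X,Y)-\kappa_{H-M}(X,Y)\bigr).$$
It is at most $J(n)$, and no summand increases when $M$ is replaced by a subset. It suffices to show that a member $M$ of $\mathcal F^{(j+1)}$ with positive deficiency contains a member of $\mathcal F^{(j)}$ with smaller deficiency.

Take $X,Y\subseteq W$ with $p=\kappa_{H-M}(X,Y)<\kappa_H(X,Y)$. Take an asteroidal triple $A_1,A_2,A_3\in\mathcal F^{(j)}$ in $M$. Use the usual flow network for disjoint $X$–$Y$ paths in $H$, in which each vertex $v$ becomes a unit-capacity arc $v^-v^+$. A system of $p$ paths in $H-M$ gives a flow that is not maximum, so there is an augmenting path $Q$.

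We claim that some augmenting walk avoids one of the $A_i$. We may assume that $Q$ visits $A_1\cup A_2\cup A_3$. No flow passes through $M$, so the first node of $Q$ in this union has the form $x^-$ and the last has the form $y^+$. Choose $A_i$ containing neither $x$ nor $y$. There is an $x$–$y$ path in $G[M\setminus A_i]$, and all its arcs are in the residual network. Substituting it for the segment of $Q$ from $x^-$ to $y^+$ proves the claim.

Augmenting gives $\kappa_{H-A_i}(X,Y)>p$, so $A_i$ has smaller deficiency than $M$. The last assertion of the lemma follows by taking $X=Y=\{v\}$ for $v\in W$. ∎

**Corollary 8.** Let $M\in\mathcal F^{(J(n))}$ and $W\subseteq M$, with $1\le|W|\le n$. Then $M$ contains disjoint adjacent connected sets $L$ and $A$ with $W\subseteq L$ and $A\in\mathcal F$.

*Proof.* Apply Lemma 7 with $H=G[M]$. Then $W$ lies in one component $L$ of $H-A$. This component is adjacent to $A$ because $H$ is connected. ∎

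The next argument is analogous to the existence of dominating paths in graphs without asteroidal triples [1].

**Lemma 9.** The instances in $\mathfrak M_k$ with $\mathcal F^{(1)}=\emptyset$ form an $r$-solvable class.

*Proof.* Fix a vertex $u$. For a heavy set $A$ avoiding $u$, let $C(A)$ be the component of $G-A$ containing $u$. Call such a set $A$ *extreme* if every heavy set disjoint from $A$ lies in $C(A)$.

Three disjoint extreme sets would form an asteroidal triple in $V(G)$. So Theorem A gives a connected transversal of the extreme sets, of width $O(r)$. Append the new vertices of a shortest path from $u$ to this transversal. The result is an $r$-sequence $S$ whose vertex set is connected and contains $u$.

Suppose a heavy set $A$ avoids $S$, and choose it with $C(A)$ maximal. Then $S\subseteq C(A)$. Since $A$ is not extreme, another component of $G-A$ contains a heavy set $B$. This set avoids $S$ and the connected set $C(A)\cup A$. Hence $C(B)\supsetneq C(A)$, a contradiction. ∎

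**Lemma 10 (descent).** Let $\mathfrak I$ be $\mathfrak M_k$ or $\mathfrak T_w$, and suppose its instances with $\mathcal F^{(1)}=\emptyset$ form a $g$-solvable class. For fixed $j$ and any $(G,\mathcal F)\in\mathfrak I$, a $g$-sequence solving $(G,\mathcal F^{(j)})$ can be continued to a $g$-sequence solving $(G,\mathcal F)$.

*Proof.* Suppose $S$ solves $(G,\mathcal F^{(i+1)})$. For each component $C$ of $G-S$ we have $(\mathcal F^{(i)}|C)^{(1)}=\emptyset$. One more round therefore solves $(G,\mathcal F^{(i)})$. Repeat $j$ times. ∎

**Lemma 11.** For all $k,d$, the class $\mathfrak M_k[K_{1,d}]$ is $r$-solvable.

*Proof.* Choose $N$ so that every connected $N$-vertex graph has a vertex of degree at least $d$ or a path on $d+1$ vertices. We show that $\mathcal F^{(J(2))}$ has no $N$ disjoint members. Theorem A and Lemmas 9 and 10 then finish the proof.

Suppose there are $N$ such members. Enlarge them to a partition of $V(G)$ into $N$ connected sets, which still belong to $\mathcal F^{(J(2))}$. A part adjacent to $d$ others would give a rich $K_{1,d}$. So there is a path of parts $M_0,\dots,M_d$.

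Fix an edge between each two consecutive parts. For $1\le i\le d$, apply Corollary 8 to $M_i$ and the ends of the fixed edges in $M_i$, obtaining $L_i$ and $A_i$. The center $M_0\cup L_1\cup\dots\cup L_d$ and the leaves $A_1,\dots,A_d$ form a rich $K_{1,d}$, a contradiction. ∎

## 5. Thin instances

**Theorem 12.** For every $Y\in\mathcal Q_3$ there are $j,w$ such that, if an instance $(G,\mathcal F)$ has no rich model of $Y$, then $(G,\mathcal F^{(j)})\in\mathfrak T_w$.

*Proof.* Take $b$ from Theorem B, and set
$$n=11b,\qquad w=n^2,\qquad j=J(n)+n.$$
Suppose the conclusion fails. Deleting members one at a time, we obtain a pairwise intersecting family $\mathcal B\subseteq\mathcal F^{(j)}$ whose minimum transversals have size exactly $w$. Let $W$ be such a transversal.

For $|Z|<w$, some members of $\mathcal B$ avoid $Z$, and they all lie in one component $\beta(Z)$ of $G-Z$. As in the standard argument for brambles [13], the set $Z\cup(W\cap\beta(Z))$ is a transversal of $\mathcal B$. Hence
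$$|W\setminus\beta(Z)|\le|Z|.\tag{1}$$

The function $U\mapsto\kappa_G(U,W)$ is the rank function of a matroid on $V(G)$, a strict gammoid [12]. Rank, closure and independence below refer to this matroid.

*Step 1. There are disjoint sets $M_1,\dots,M_n\in\mathcal F^{(J(n))}$ and vertices $x_i\in M_i$ such that $X=\{x_1,\dots,x_n\}$ is independent.*

Take the largest $s\le n$ for which there are disjoint $M_1,\dots,M_s\in\mathcal F^{(J(n))}$, each of rank less than $n$, with independent representatives $x_1,\dots,x_s$. If $s=n$, we are done.

Otherwise, let $U$ be the closure of $M_1\cup\dots\cup M_s$. Its rank is less than $n^2=w$. By Menger's theorem, a set $Z$ of size less than $w$ meets all $U$–$W$ paths. Choose $B\in\mathcal B$ avoiding $Z$. Since $B$ is connected and meets $W$, it avoids $U$.

The set $B$ contains $3^n\ge n$ disjoint members of $\mathcal F^{(J(n))}$. If one had rank less than $n$, we could add it with any of its vertices as representative, since it avoids $U$. This contradicts the choice of $s$. So all of them have rank at least $n$. We can then choose independent representatives greedily from $n$ of them, which completes Step 1.

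*Step 2. If $X_1,X_2\subseteq X$ each have more than $2b$ elements, then $\kappa_G(X_1,X_2)>b$.*

Take $n$ disjoint $X$–$W$ paths, and let $|Z|\le b$. At most $b$ of the paths meet $Z$. By (1), at most $b$ of them end outside $\beta(Z)$. So at most $2b$ vertices of $X$ lie outside $\beta(Z)$. Both $X_1$ and $X_2$ therefore meet $\beta(Z)$, and Menger's theorem gives the claim.

*Step 3. Contracting heavy sets.*

For $i=1,\dots,n$ in turn, apply Lemma 7 to $M_i$ in the graph $G-(A_1\cup\dots\cup A_{i-1})$, with $X$ as the distinguished set. This gives heavy sets $A_i\subseteq M_i\setminus X$ such that Step 2 remains true in
$$G^*=G-(A_1\cup\dots\cup A_n).$$

Obtain $H$ from $G$ by contracting each $A_i$ to a vertex $a_i$, and apply Theorem B to $H$ and $\{a_1,\dots,a_n\}$. Its first outcome would lift to a rich model of $Y$ in $G$. So there is $Z\subseteq V(H)$, with $|Z|\le b$, such that every component of $H-Z$ contains at most $n/2$ of the $a_i$.

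The images of the $M_i$ in $H$ are disjoint and connected. Let $X'$ consist of those $x_i$ for which the image of $M_i$ avoids $Z$. Then $|X'|\ge n-b$. Each $x_i\in X'$ lies in the same component of $H-Z$ as $a_i$, so every component contains at most $n/2$ vertices of $X'$.

Collect components one at a time until they contain more than $2b$ vertices of $X'$. Let $X_1$ be the set of these vertices, and let $X_2=X'\setminus X_1$. Then $|X_1|\le2b+n/2$, so $|X_2|\ge n/2-3b>2b$.

The set $Z$ separates $X_1$ from $X_2$ in $H$. Since $G^*$ is a subgraph of $H$, we get $\kappa_{G^*}(X_1,X_2)\le b$. This contradicts Step 2 for $G^*$. ∎

We next extend the bounded-treewidth base cases of [6, 7] to thin instances. Part (c) uses a layering in the style of [3] and the ordering of a path from [10].

**Lemma 13.**

(a) In an instance of $\mathfrak T_w$, every family $\mathcal A\subseteq\mathcal F$ with no $d+1$ disjoint members has a transversal of size at most some $\tau(w,d)$.

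(b) For every path $P$, the class $\mathfrak T_w[P]$ is $1$-solvable.

(c) For every $d$, the class $\mathfrak T_w[K_{1,d}]$ is $(\log r)$-solvable.

*Proof.* (a) Put $\tau(w,0)=0$. For $d\ge1$, the connected sets containing $d$ disjoint members of $\mathcal A$ are heavy and pairwise intersect. Delete at most $w$ vertices meeting them all. No remaining component contains $d$ disjoint members, and at most $d$ components contain a member at all. So $\tau(w,d)=w+d\,\tau(w,d-1)$ works.

(b) We use induction on the number $\ell$ of vertices of $P$. If $\ell=1$, then $\mathcal F$ is empty. For $\ell\ge2$, consider the connected sets containing a rich model of the $(\ell-1)$-vertex path. They are heavy.

They also pairwise intersect. Otherwise, join two disjoint models by a shortest path. Each model has a subpath of at least $\ell/2$ branch sets ending at the branch set met by the joining path. Together these give a rich model of $P$.

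Delete at most $w$ vertices meeting all these sets, and apply induction in each remaining component.

(c) Let $\tau=\tau(w,d)$. Choose a vertex $u$ and set $U_0=Z_0=\{u\}$. Suppose a connected set $U_{i-1}\ne V(G)$ has been defined. Consider the heavy sets disjoint from and adjacent to $U_{i-1}$. There are no $d+1$ disjoint such sets, since merging one of them with $U_{i-1}$ would give a rich $K_{1,d}$. By (a), they have a transversal $T_i\subseteq V(G)\setminus U_{i-1}$ of size at most $\tau$.

Let $D_i$ be the component of $G-T_i$ containing $U_{i-1}$. Put $Z_i=N(D_i)\subseteq T_i$ and $U_i=D_i\cup Z_i$. Then $U_i$ is connected and contains $U_{i-1}$ and all its neighbors. Hence the process ends with $U_i=V(G)$.

Define layers $L_0=U_0$ and $L_i=U_i\setminus U_{i-1}$. We have $Z_i\subseteq L_i$, and every edge leaving $U_i$ goes from $Z_i$ to $L_{i+1}$.

Let $S=\bigcup_iZ_i$. Each component $C$ of $G-S$ is a component of $G[D_i\setminus U_{i-1}]$ for some $i$. It is adjacent to $U_{i-1}$ and avoids $T_i$, so it is not heavy. Also $N(C)\subseteq Z_{i-1}\cup Z_i$. Thus $S$ solves the instance and is $2\tau$-tame.

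Put $s=\lceil\log r\rceil$. Let the *priority* of an index $i$ be the largest $p\le s$ such that $2^p$ divides $i$. List the sets $Z_i$ in order of nonincreasing priority.

Suppose $v\in L_j$ reaches a vertex of $Z_i$. Then $|i-j|\le r$, and no index strictly between $i$ and $j$ has higher priority than $i$. Between two indices of the same priority $p<s$ lies one of higher priority. So for each $p<s$ there is at most one possible $i$ on each side of $j$. There are at most three possible indices of priority $s$. Counting $i=j$ as well, the width is at most $(2s+4)\tau$. ∎

## 6. The induction

Throughout this section, $\mathfrak I$ is $\mathfrak M_k$ or $\mathfrak T_w$. We allow several marked graphs to be excluded at once.

**Lemma 14 (cones).** Suppose $\mathfrak I[Y_1\sqcup K_1,\dots,Y_p\sqcup K_1]$ is $g$-solvable. If $\mathfrak I=\mathfrak M_k$, suppose also that $g(r)\ge r$. Then $\mathfrak I[Y_1^+,\dots,Y_p^+]$ is $(r\,g(r))$-solvable.

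*Proof.* Let $(G,\mathcal F)\in\mathfrak I[Y_1^+,\dots,Y_p^+]$. Put $a=1$ if $\mathfrak I=\mathfrak M_k$, and $a=2w$ if $\mathfrak I=\mathfrak T_w$. Call a heavy set $C\ne V(G)$ *good* if $G-C$ has at most $a$ components.

*Claim. For every good $C$ there is a $g$-sequence $S_C$ in $G[C]$ such that every heavy component $C'$ of $G[C]-S_C$ is good and satisfies $N_G(C')\subseteq C$.*

Let $O$ be a component of $G-C$, and let $D\subseteq C$ be connected. The heavy subsets of $D$ adjacent to $O$ define a subinstance on $G[D]$. It has no rich model of any $Y_i\sqcup K_1$. Indeed, adding $O$ to the branch set of $K_1$ would give a rich model of $Y_i^+$ in $G$.

Apply the hypothesis in at most $a$ rounds, one for each $O$. This gives a $g$-sequence in $G[C]$ after which no heavy component is adjacent to $G-C$. For every remaining component $D$, the graph $G-D$ has at most $a'=O(1)$ components. It remains to reduce $a'$ to $a$ for heavy components.

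Suppose first that $\mathfrak I=\mathfrak M_k$. For each component of $G-D$, choose a vertex of $D$ adjacent to it. Join the chosen vertices to one vertex of $D$ by shortest paths in $G[D]$. Their union $L$ is connected, and has width at most $a'(2r+1)=O(g(r))$ in any order. Append $L$. For every component $D'$ of $G[D]-L$, the graph $G-D'$ is connected, as required.

Now suppose that $\mathfrak I=\mathfrak T_w$. Let $D$ be a heavy remaining component such that $G-D$ has components $O_1,\dots,O_q$ with $q>2w$. The heavy sets containing more than $q/2$ of the sets $O_i$ pairwise intersect. Let $Z$ be a transversal of them with $|Z|\le w$, and append $Z\cap D$.

Let $D'$ be a heavy component of $G[D]-Z$. At most $q/2$ of the $O_i$ are both adjacent to $D'$ and disjoint from $Z$, since their union with $D'$ is heavy and avoids $Z$. Every component of $G-D'$ contains a neighbor of $D'$, so it meets $Z$ or contains one of these $O_i$. Hence $G-D'$ has at most $w+q/2<q$ components. At most $a'$ such rounds make all heavy components good. This proves the claim.

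Build a rooted tree of sets as follows. The root is $V(G)$, and $S_{V(G)}$ consists of one arbitrary vertex. The children of a node $C$ are the heavy components of $G[C]-S_C$. They are good, and we give them the sequences from the claim. Each child is a proper subset of its parent: this is clear at the root, and any other node $C$ has a neighbor outside $C$. So the tree is finite.

Concatenate the $S_C$ in order of depth, obtaining $S$. Every component of $G-S$ is a non-heavy component of some $G[C]-S_C$. Thus $S$ solves the instance and is $O(1)$-tame.

Fix a vertex $v$, and let $C_0\supset\dots\supset C_m$ be the nodes containing it. All neighbors of a node $C$ are listed before $S_C$. So $v$ can reach a vertex of $S_C$ only if $v\in C$, and only by a path inside $C$.

Since $N(C_{i+1})\subseteq C_i$, when $m\ge r$ every path of length at most $r$ from $v$ stays in $C_{m-r}$. This set avoids $S_{C_i}$ for all $i<m-r$. Hence at most $r+1$ sequences contribute, and the width is $O(r\,g(r))$. ∎

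Call a family of marked graphs *admissible* if it contains $K_1$ and is closed under disjoint unions. All the families $\mathcal R_t,\mathcal S_t,\mathcal Q_t$ are admissible.

**Lemma 15 (trees of cones).** Let $\mathcal X_1,\dots,\mathcal X_p$ be admissible. Suppose $\mathfrak I[Y_1^+,\dots,Y_p^+]$ is $g$-solvable for all choices of $Y_i\in\mathcal X_i$. Then $\mathfrak I[X_1,\dots,X_p]$ is $g$-solvable for all choices of $X_i\in\mathbf T(\mathcal X_i)$.

*Proof.* The leaves of a rich model of $K_{1,3}$ form an asteroidal triple in $V(G)$. Moreover, $K_{1,3}=(3K_1)^+$, and $3K_1\in\mathcal X_i$ for every $i$. So the instances of $\mathfrak I$ with $\mathcal F^{(1)}=\emptyset$ are $g$-solvable, and Lemma 10 applies.

Let $\Gamma_0(Y)=K_1$, and call its vertex the root. Obtain $\Gamma_{h+1}(Y)$ by attaching a copy of $Y$ at every marked vertex of $\Gamma_h(Y)$. Equivalently, $\Gamma_{h+1}(Y)$ is obtained from $Y^+$ by gluing a copy of $\Gamma_h(Y)$, by its root, to each marked vertex.

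Let $Y_i\in\mathcal X_i$ be the disjoint union of the initial edgeless graph and all graphs attached in the construction of $X_i$. For some $h^*$, each $X_i$ is a subgraph of $\Gamma_{h^*}(Y_i)$, with marks preserved.

Let $(G,\mathcal F)\in\mathfrak I[X_1,\dots,X_p]$, with $\mathcal F\ne\emptyset$. For a heavy set $M$, let $h_i(M)$ be the largest $h$ with the following property:

> For every $v\in M$, the graph $G[M]$ has a rich model of $\Gamma_h(Y_i)$ with $v$ in the root branch set.

Then $0\le h_i(M)<h^*$. The value $h_i(M)$ does not decrease on passing to a connected superset, since the root branch set can be extended along a path. Write $h_i=h_i(V(G))$, and let
$$\mathcal E=\{M\in\mathcal F:\ h_i(M)=h_i\text{ for all }i\}.$$
Then $(G,\mathcal E)$ is a subinstance. Put $n=1+\max_i|V(Y_i)|$ and $j=J(n)$.

*Claim. For each $i$, there is no $\mathcal E^{(j)}$-rich model of $(Y_i\sqcup Y_i)^+$ in $G$.*

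Suppose there is one, and let $v\in V(G)$. The graph $(Y_i\sqcup Y_i)^+$ consists of two copies of $Y_i^+$ sharing their apex. A shortest path from $v$ to the model ends in a branch set of one of these copies. Merge this path and all branch sets of that copy into the apex branch set. We obtain an $\mathcal E^{(j)}$-rich model $(B_x)$ of $Y_i^+$ with $v$ in the apex branch set.

Fix an edge of $G$ representing each edge of $Y_i^+$. For a marked vertex $x$, let $W_x\subseteq B_x$ consist of the ends of these edges in $B_x$, together with $v$ if $x$ is the apex. Then $1\le|W_x|\le n$. Corollary 8, applied to $\mathcal E$, gives disjoint adjacent connected sets $L_x,A_x\subseteq B_x$ with $W_x\subseteq L_x$ and $A_x\in\mathcal E$.

In $G[A_x]$, choose an $\mathcal F$-rich model of $\Gamma_{h_i}(Y_i)$ whose root branch set contains a neighbor of $L_x$. Add $L_x$ to that branch set. These models, together with the sets $B_x$ for unmarked $x$, form an $\mathcal F$-rich model of $\Gamma_{h_i+1}(Y_i)$ with $v$ in the root branch set. Since $v$ was arbitrary, this contradicts the definition of $h_i$. The claim follows.

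By the claim and the hypothesis, a $g$-sequence solves $(G,\mathcal E^{(j)})$. By Lemma 10, a $g$-sequence solves $(G,\mathcal E)$. Every heavy component $C$ left by this sequence satisfies $\sum_ih_i(C)<\sum_ih_i$. Repeat the argument in each $(G[C],\mathcal F|C)$. After at most $ph^*$ repetitions, no heavy component remains. ∎

## 7. Proofs of the main results

Say that $\mathfrak I[\mathcal X_1,\dots,\mathcal X_p]$ is $g$-solvable if $\mathfrak I[X_1,\dots,X_p]$ is $g$-solvable for each choice of $X_i\in\mathcal X_i$. For admissible families, Lemmas 14 and 15 give
$$
\mathfrak I[\mathcal X_1,\dots,\mathcal X_p]\text{ is $g$-solvable}
\ \Longrightarrow\
\mathfrak I[\mathbf T(\mathcal X_1),\dots,\mathbf T(\mathcal X_p)]\text{ is $rg$-solvable},\tag{2}
$$
provided that $g(r)\ge r$ when $\mathfrak I=\mathfrak M_k$.

**Proposition 16.** For every $k$:

(a) $\mathfrak M_k[\mathcal R_t]$ is $r^{t-1}$-solvable for $t\ge2$.

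(b) $\mathfrak M_k[\mathcal R_t,\mathcal Q_t]$ is $(r^{t-2}\log r)$-solvable for $t\ge3$.

(c) $\mathfrak M_k[\mathcal S_t]$ is $r^{t-2}$-solvable for $t\ge3$.

*Proof.* By (2), it suffices to prove each statement for the smallest $t$.

(a) Cones over members of $\mathcal R_1$ are stars. Apply Lemmas 11 and 15.

(b) By Lemmas 13(c) and 15, $\mathfrak T_w[\mathcal R_2]$ is $(\log r)$-solvable for every $w$. By (2), $\mathfrak T_w[\mathcal R_3]$ is $(r\log r)$-solvable.

Let $X\in\mathcal R_3$, $Y\in\mathcal Q_3$ and $(G,\mathcal F)\in\mathfrak M_k[X,Y]$. Theorem 12 gives $j,w$, depending only on $Y$, such that $(G,\mathcal F^{(j)})\in\mathfrak T_w[X]$. This instance is solved by an $(r\log r)$-sequence. By Lemmas 9 and 10, so is $(G,\mathcal F)$.

(c) Every member of $\mathcal S_2$ is a subgraph of a path. So Lemma 13(b) and (2) show that $\mathfrak T_w[\mathcal S_3]$ is $r$-solvable for every $w$.

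Let $X\in\mathcal S_3\subseteq\mathcal Q_3$ and $(G,\mathcal F)\in\mathfrak M_k[X]$. Theorem 12, with $Y=X$, gives $(G,\mathcal F^{(j)})\in\mathfrak T_w[X]$. This instance is solved by an $r$-sequence. By Lemmas 9 and 10, so is $(G,\mathcal F)$. ∎

**Proof of Theorem 1.** The class $\mathcal C$ contains $\mathcal R_{t-1}$, so all three lower bounds follow from Proposition 6.

For the upper bounds, choose $k$ with $K_k\notin\mathcal C$. It suffices to consider connected $G\in\mathcal C$. Let $\mathcal F$ consist of all connected sets of $G$. If $\mathcal C$ does not contain a family, then some fixed member of that family has no model in any graph of $\mathcal C$. Parts (c), (b) and (a) of Proposition 16 therefore apply in the three respective cases. The resulting sequence lists every vertex of $G$, so its width bounds $\mathrm{wcol}_r(G)$. ∎

**Proof of Corollary 2.** Proposition 16(a) gives $O(r^{\mathrm{rtd}_2(X)-1})$ for $X$-minor-free graphs.

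The graph $K_{s,m}$ is a subgraph of an $s$-fold cone over an edgeless graph, so $\mathrm{rtd}_2(K_{s,m})\le s+1$. This gives the upper bound $O(r^s)$.

For the lower bound, we show by induction on $s\ge3$ that members of $\mathcal Q_{s+1}$ have no $K_{s,s}$ minor. For $s=3$, they are planar. For $s>3$, such a minor would lie in one block, and hence in a cone $Y^+$ with $Y\in\mathcal Q_s$. Then $Y$ would have a $K_{s-1,s-1}$ minor, a contradiction. Proposition 6 now gives $\Omega(r^s)$. This also forces $\mathrm{rtd}_2(K_{s,s})=s+1$, and shows that the general bound is attained for every value at least 4.

Graphs of Euler genus at most $\gamma$ include all members of $\mathcal Q_4$ and exclude $K_{3,2\gamma+3}$ as a minor. Their growth rate is therefore $\Theta(r^3)$.

Finally, members of $\mathcal R_{t-1}$ have treewidth at most $t-2$, while $K_t\in\mathcal R_t\cap\mathcal S_t$. The first case of Theorem 1 gives $\Theta(r^{t-2})$ for $K_t$-minor-free graphs. ∎

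Theorem 1 also determines the exponent $f(X)$ studied in [6], the infimum of those $\alpha$ for which $X$-minor-free graphs have $\mathrm{wcol}_r=O(r^\alpha)$. Let $t=\mathrm{rtd}_2(X)\ge3$. Since $\mathrm{rtd}_2$ is minor-monotone [6], this is the value of $t$ in Theorem 1. Hence $f(X)=t-2$ if $X$ is a minor of a member of $\mathcal Q_t$, and $f(X)=t-1$ otherwise.
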